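\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\ChatS}{\widehat C_{\rm S}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Optimal Stabilization Prefactors]{Optimal Stabilization Prefactors for the Schr\"odinger Equation: Arbitrary Control Regions on Tori and Sharp Constants}
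\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ChatS(\delta)$ be the optimal prefactor with which bounded feedbacks
stabilize the free Schr\"odinger equation at rate $\delta$. Huang, Quan and
Wang proved that $\log\ChatS(\delta)\asymp\sqrt\delta$ if the control region
leaves an open hole and the observability cost is at most $e^{C/T}$. We show
that on $\T^n$ the second hypothesis holds for every nonempty open set; the
bound previously available was a tower of $n$ exponentials. For strips and for
exteriors of balls we obtain the sharp law
$$
\log\ChatS(\delta)=\rho\sqrt\delta+O(\log\delta),
$$
where $\rho$ is the largest distance to the control region. This law fails for
small balls in $\T^n$, $n\ge2$. Finally, we treat control regions without a
hole. On $\T^n$ with $n\le3$, every dense open set gives $\ChatS\equiv1$. For
$n\ge4$, some dense open sets give $\log\ChatS(\delta)\asymp\sqrt\delta$.
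\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $\Omega$ is $\R^n$, the torus $\T^n=(\R/2\pi\Z)^n$, or a bounded
connected smooth domain in $\R^n$, and $\omega\subset\Omega$ is open and
nonempty. The controlled equation is
\begin{equation}\label{eq:system}
\partial_ty=i\Delta_\Omega y+\one_\omega u
\qquad\text{in }(0,\infty)\times\Omega,
\end{equation}
with the Dirichlet condition when $\Omega$ has a boundary. We write
\[
X=L^2(\Omega),\qquad H=-\Delta_\Omega,\qquad A=-iH,\qquad
U(t)=e^{tA},\qquad B=\one_\omega .
\]
Inner products are linear in the first variable. For $K\in\Lcal(X)$ and
$\delta>0$, put $A_K=A+BK$ and
\[
C_{\rm S}(\delta,K)=\sup_{t\ge0}e^{\delta t}\norm{e^{tA_K}},
\qquad
\ChatS(\delta)=\inf_{K\in\Lcal(X)}C_{\rm S}(\delta,K)\in[1,+\infty].
\]

The growth of $\ChatS(\delta)$ as $\delta\to\infty$ was determined for
finite-dimensional systems by Quan and Wang~\cite{QW}. Bounds of the form
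$e^{C\sqrt\delta}$ for particular feedbacks are obtained, for instance,
in~\cite{GHMXZ}. For \eqref{eq:system}, Huang, Quan and
Wang~\cite[Theorem~1.2]{HQW} proved that
\begin{equation}\label{eq:law}
e^{c\sqrt\delta}\le\ChatS(\delta)\le e^{C\sqrt\delta}
\qquad\text{for all large }\delta,
\end{equation}
with unspecified $c,C>0$, under the following two assumptions.

\medskip
\noindent\textbf{(H1) Open hole.} The set $\omega$ is not dense in $\Omega$.

\medskip
\noindent\textbf{(H2) Small-time observability.} There is $C_0$ such that,
for all small $T>0$,
\[
\norm z^2\le C_0e^{C_0/T}\int_0^T\norm{BU(t)z}^2dt,\qquad z\in X.
\]

On tori, they derive (H2) from the results of Miller~\cite{Miller04}, for
strips and under the geometric control condition. Observability itself holds
from every open subset of $\T^n$ \cite{Jaffard,Komornik92,AM}. However, the
best bound we know for its small-time cost is that of Le Balc'h and
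Yu~\cite{LY}: for a ball of radius $\eps$, it is an $n$-fold iterated
exponential of $C(\eps T)^{-C'}$. The case where (H1) fails and
$|\Omega\setminus\omega|>0$ is left open in~\cite{HQW}.

We ask whether (H2) is needed on tori, what the constant in \eqref{eq:law} is,
and what happens without (H1). Our main result answers the first question.

\begin{theorem}\label{thm:torus}
Let $\Omega=\T^n$ and $\kappa_n=3n^2+10n+1$. There is $C=C(n)$ such that, if
$\omega$ contains a ball of radius $\eps\in(0,1]$, then
\begin{equation}\label{eq:torus-obs}
\norm z^2\le\exp\Big(\frac{C}{\eps^{\kappa_n}T}\Big)
\int_0^T\norm{BU(t)z}^2dt,\qquad z\in X,\quad 0<T\le1,
\end{equation}
and
\begin{equation}\label{eq:torus-upper}
\ChatS(\delta)\le\exp\big(C\eps^{-\kappa_n}\sqrt\delta\big),\qquad\delta\ge1.
\end{equation}
In particular, {\rm(H2)} always holds on $\T^n$, and \eqref{eq:law} holds for
every $\omega$ that is not dense.
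\end{theorem}

For the second question, let $\dist$ be the geodesic distance in $\Omega$ and
set
\[
\rho=\sup_{x\in\Omega}\dist(x,\omega).
\]
We also use a weak form of observability for the wave equation.

\medskip
\noindent\textbf{(W$_\ell$) Wave observability in time $\ell>0$.} There is
$\Gamma\ge1$ such that
\[
\norm v\le\Gamma\sup_{|r|\le\ell}\big\|B\cos(r\sqrt H)v\big\|,\qquad v\in X.
\]

\begin{theorem}\label{thm:constant}
The following statements hold.
\begin{enumerate}[label=\rm(\roman*)]
\item For all $\Omega$ and $\omega$, we have
$\liminf_{\delta\to\infty}\delta^{-1/2}\log\ChatS(\delta)\ge\rho$.
\item If {\rm(W$_\ell$)} holds, then
$\ChatS(\delta)\le C\delta e^{\ell\sqrt\delta}$ for $\delta\ge1$.
\item Let $\rho>0$. Suppose either that $\Omega=\R^n$ and $\R^n\setminus\omega$
lies in a closed slab of width $2\rho$, or that $\Omega=\T^n$ and
$\omega=\omega_1\times\T^{n-1}$ with $\omega_1$ a finite union of intervals.
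Then
\begin{equation}\label{eq:sharp}
\log\ChatS(\delta)=\rho\sqrt\delta+O(\log\delta).
\end{equation}
\item Let $n\ge2$, and let $\omega\subset\T^n$ be a ball of sufficiently small
radius $\eps$. Then
\[
\liminf_{\delta\to\infty}\delta^{-1/2}\log\ChatS(\delta)
\ge c(n)\sqrt{\log(1/\eps)}.
\]
Since $\rho\le\pi\sqrt n$, the law \eqref{eq:sharp} is false in general.
\end{enumerate}
\end{theorem}

The answer to the third question involves the space
\[
\Ncal=\{v\in D(A):\ v=0\text{ a.e. on }\omega\}.
\]

\begin{theorem}\label{thm:dense}
Suppose that $\Omega=\T^n$, or that $\Omega=\R^n$ and $\R^n\setminus\omega$ is
bounded, or that $\Omega$ is a bounded domain and {\rm(W$_\ell$)} holds for
some $\ell$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\Ncal=\{0\}$, then $\ChatS(\delta)=1$ for every $\delta>0$.
Otherwise $\ChatS(\delta)\ge c\delta$ for some $c>0$.
\item Let $n\le3$. If $\omega$ is dense, then $\ChatS\equiv1$. If it is not,
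then \eqref{eq:law} holds.
\item For each $n\ge4$, there is a dense open set $\omega\subset\T^n$ for
which \eqref{eq:law} holds.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:main}
\leavevmode
\begin{enumerate}[label=\rm(\roman*)]
\item On $\T^n$, assumption {\rm(H1)} is thus equivalent to \eqref{eq:law}
exactly when $n\le3$. In these dimensions a control region of arbitrarily
small measure can have the same optimal prefactor as full control.

\item The order $1/T$ in \eqref{eq:torus-obs} is optimal under {\rm(H1)}
\cite{Miller04}. For $n\ge2$, its coefficient must also blow up as $\eps\to0$.
Indeed, a cost $e^{\beta/T}$ gives
$\limsup\delta^{-1/2}\log\ChatS(\delta)\le\sqrt{2\beta}$ by
\eqref{eq:cost-prefactor} below. Hence $\beta\ge c\log(1/\eps)$ for a ball of
radius $\eps$, by Theorem~\ref{thm:constant}{\rm(iv)}. A related phenomenon
for the heat equation was found by Laurent and L\'eautaud~\cite{LL}.

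\item Some questions remain open. We do not know whether
$\delta^{-1/2}\log\ChatS(\delta)$ has a limit for every $\omega$, nor which
growth rates occur for dense sets when $n\ge4$. The exponent $\kappa_n$ has not
been optimized. For $n=2$ and the fixed time $T=2\pi$, an estimate of Tao
quoted in~\cite{LY} has a better dependence on $\eps$.
\end{enumerate}
\end{remark}

\section{Proofs of the main theorems}

Subsection~\ref{sec:reductions} contains two general tools. The next five
subsections prove the individual estimates, and Subsection~\ref{sec:assembly}
assembles them. For $k\in\R^n$ and $j\in\Z^n$, we write
\[
q_k(j)=|k+j|^2-|k|^2=2k\cdot j+|j|^2.
\]

\subsection{Lyapunov operators and test trajectories}\label{sec:reductions}

Let $\mathcal C$ be the space of operators $Y\in\Lcal(X)$ for which the form
$-\ip{Yv}{Aw}-\ip{YAv}{w}$ on $D(A)$ is bounded in the norm of $X$.
Equivalently, $Y$ preserves $D(A)$ and $[A,Y]=AY-YA$ extends to a bounded
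operator. This space is stable under adjoints, and $[A,Y^*]=[A,Y]^*$. For
$f\in L^1(0,\infty)$, define the strong integral
\[
Y_f=\int_0^\infty f(t)U(-t)BU(t)\,dt.
\]
If $f\in W^{1,1}(0,\infty)$, an integration by parts in the form above gives
\begin{equation}\label{eq:commutator}
Y_f\in\mathcal C,\qquad [A,Y_f]=f(0)B+Y_{f'}.
\end{equation}
We also set
\[
\Ecal_\delta(z)=\Big(\int_0^\infty e^{-2\delta t}\norm{BU(t)z}^2dt\Big)^{1/2}
\le(2\delta)^{-1/2}\norm z.
\]

The next lemma is the Lyapunov form of the classical Gramian method
\cite{Slemrod,Komornik97}. It gives the square root of a condition number,
whereas the similarity argument of~\cite{HQW} gives the condition number
itself. This is needed for the sharp constant.

\begin{lemma}\label{lem:lyapunov}
Let $P=P^*\in\mathcal C$ satisfy $aI\le P\le bI$ with $a>0$, and
$[A,P]+2\delta P\le2\mu B$ for some $\mu>0$. Then
$\ChatS(\delta)\le\sqrt{b/a}$. In particular,
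\begin{equation}\label{eq:gramian}
\norm z\le\Lambda\,\Ecal_\delta(z)\ \text{ for all }z\in X
\quad\Longrightarrow\quad
\ChatS(\delta)\le\Lambda/\sqrt{2\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $K=-\mu BP^{-1}$ and $G=A+P^{-1}([A,P]-\mu B)$, a bounded perturbation of
$A$. For $w_0\in D(A)$, put $w=e^{tG}w_0$ and $y=Pw$. Then $y(t)\in D(A)$ and
$y'=APw-\mu Bw=A_Ky$. Moreover,
\[
\frac d{dt}\ip{Pw}{w}=\ip{[A,P]w}{w}-2\mu\norm{Bw}^2\le-2\delta\ip{Pw}{w}.
\]
Since $\ip{Pw}{w}=\ip{P^{-1}y}{y}$, we get
$\norm{y(t)}^2\le(b/a)e^{-2\delta t}\norm{y(0)}^2$. This proves the first
claim, because $PD(A)$ is dense. For \eqref{eq:gramian}, take $P=Y_f$ with
$f(t)=e^{-2\delta t}$. Then $\Lambda^{-2}I\le P\le(2\delta)^{-1}I$, and
$[A,P]+2\delta P=B$ by \eqref{eq:commutator}.
\end{proof}

In particular, if $\norm z^2\le C(T)\int_0^T\norm{BU(t)z}^2dt$ for all $z$,
then
\begin{equation}\label{eq:cost-prefactor}
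\ChatS(\delta)^2\le\frac{C(T)e^{2\delta T}}{2\delta}.
\end{equation}

The second lemma is a version of the chain argument of \cite{QW,HQW} that
allows errors.

\begin{lemma}\label{lem:test}
Let $z(t)$ be a polynomial in $t$ with coefficients in $\Ncal$. If
$\ChatS(\delta)<\infty$, then
\[
\norm{z(0)}\le\ChatS(\delta)\int_0^\infty e^{-\delta t}\norm{z'(t)-Az(t)}dt.
\]
\end{lemma}

\begin{proof}
Let $C_{\rm S}(\delta,K)<\infty$ and $y(t)=e^{tA_K}z(0)$. Since $Bz=0$, we
have $\frac d{dt}\ip yz=\ip y{z'-Az}$. Integrate over $(0,\infty)$, use
$\norm{y(t)}\le C_{\rm S}(\delta,K)e^{-\delta t}\norm{z(0)}$, and take the
infimum over $K$.
\end{proof}

\subsection{Small-time observability on the torus}

For each frequency $k$, we construct a measure of mass $e^{C/T}$ on a small
space-time box that almost isolates the mode $k$. Passing from such measures to
an $L^2$ inequality is an idea of Kahane~\cite{Kahane}. The construction
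separates the lattice directions that are resonant with $k$ from the others,
as in the qualitative analysis of~\cite{AM}. The nonresonant directions are
removed by equidistribution, at a cost small enough that no induction on the
dimension is needed.

We start with a standard Logvinenko--Sereda inequality; compare
\cite{Kovrijkine}.

\begin{lemma}\label{lem:LS}
Let $f$ be a finite sum of exponentials $e^{i\lambda t}$ with
$\lambda\in[-W,W]$. Let $E\subset\R$ be closed, and suppose that
$|E\cap I|\ge\gamma L>0$ for every interval $I$ of length $L$. Then
\[
\sup_\R|f|\le2(2e/\gamma)^{2eLW+1}\sup_E|f|.
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor2eLW\rfloor+1$. A closed interval $I$ of length $L$ contains
points $t_1<\dots<t_m$ of $E$ with $t_{i+1}-t_i\ge\gamma L/m$. Lagrange
interpolation at these points and Bernstein's inequality give
\[
\sup_I|f|\le\frac{(2m/\gamma)^{m-1}}{(m-1)!}\sup_E|f|
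+\frac{(LW)^m}{m!}\sup_\R|f|.
\]
Since $m!\ge(m/e)^m$, the first coefficient is at most $(2e/\gamma)^m$ and the
second is at most $1/2$. Take the supremum over $I$.
\end{proof}

In the rest of this subsection, $Q_\eps=[-\eps,\eps]^n$, and $p=1/\eps$ is
larger than a constant depending only on $n$. Fix an even function
$\beta_0\in C_c^\infty((-1,1)^n)$ with $0\le\beta_0\le\beta_0(0)=1$ and
nonnegative Fourier transform. Let
$\beta(x)=\sum_l\hat\beta(l)e^{il\cdot x}$ be the periodization of
$\beta_0(x/\eps)$, and let $\gamma=p^{-n-1}$. For $p$ large,
\begin{equation}\label{eq:beta}
\hat\beta\ge0,\qquad\sum_l\hat\beta(l)=1,\qquad
\hat\beta(0)\ge3\gamma,\qquad\sum_{|l|>p^2}\hat\beta(l)\le\gamma.
\end{equation}

\begin{lemma}\label{lem:multiplier}
For all $k\in\R^n$ and $0<T\le1$, there is a complex measure $\mu_k$ on
$[-T,T]\times Q_{3\eps}$, of total variation at most $\exp(2p^{\kappa_n}/T)$,
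such that
\[
F_k(j)=\int e^{i(j\cdot x-tq_k(j))}d\mu_k(t,x)
\]
satisfies $F_k(0)=1$ and $|F_k(j)|\le e^{-p}$ for all $j\in\Z^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
For a function $G$ on $\Z^n$, write $\norm G_*\le c$ if
$G(j)=\int e^{ij\cdot x}d\nu(x)$ for a measure $\nu$ on $Q_\eps$ of total
variation at most $c$. By the Hahn--Banach theorem, a function $g$ on a set
$\Sigma\subset\Z^n$ extends to such a $G$ provided that
$|\sum g(j)c_j|\le c\sup_{Q_\eps}|\sum c_je^{ij\cdot x}|$ for all finite sums
over $\Sigma$.

\emph{Step 1: the resonant subspace.} For $0\le i\le n+1$, let
\[
V_i=\operatorname{span}\{l\in\Z^n:\ |l|\le p^2,\ T|k\cdot l|\le p^{(3n+8)i}\}.
\]
These spaces increase, so $V_i=V_{i+1}$ for some $i\le n$. Fix such an $i$, and
put
\[
V=V_i,\qquad R=p^{(3n+8)i+2n}/T,\qquad k=k'+k'',\quad k'\in V,\quad k''\perp V.
\]
Thus $p^2\le RT\le p^{\kappa_n-1}$. Choose a basis of $V$ among the vectors
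defining $V_i$. Its Gram determinant is a positive integer, so the vectors of
the dual basis of $V$ have length at most $p^{2n-2}$. Expanding $k'$ in the
dual basis gives
\begin{equation}\label{eq:kprime}
|k'|\le np^{2n-2}\cdot p^{-2n}R\le R/p.
\end{equation}
If $l\in\Z^n\setminus V$ and $|l|\le p^2$, then $l\notin V_{i+1}$, and so
$|k\cdot l|>p^{n+8}R$. By \eqref{eq:kprime},
\begin{equation}\label{eq:nonresonant}
|k''\cdot l|\ge\tfrac12p^{n+8}R.
\end{equation}

\emph{Step 2: nearby frequencies.} Apply Lemma~\ref{lem:LS} with
$E=[-\eps,\eps]+2\pi\Z$, $L=2\pi$ and $W=R$. It bounds the mean of a
trigonometric polynomial of degree at most $R$ in one variable by
$2(2e\pi p)^{4\pi eR+1}$ times its supremum on $[-\eps,\eps]$. By Hahn--Banach
and a tensor product, there is $G_1$ with
\[
G_1(0)=1,\qquad G_1(j)=0\ \text{ for }0<|j|\le R,\qquad\norm{G_1}_*\le e^{pR}.
\]

\emph{Step 3: nonresonant frequencies.} Now let $L=p^{-6}/R$ and $W=p^5R^2$.
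Fix $x\in V^\perp$ and an interval $I$ of length $L$. Expand $\beta$ in its
Fourier series in the average $L^{-1}\int_I\beta(x+tk'')\,dt$. By
\eqref{eq:beta}, the terms with $l\in V$ contribute at least $3\gamma$. The
other terms with $|l|\le p^2$ contribute at most $4p^{-n-2}\le\gamma$ in
modulus, by \eqref{eq:nonresonant}. The remaining terms contribute at most
$\gamma$ in modulus. The average is therefore at least $\gamma$. Hence
Lemma~\ref{lem:LS} applies to
\[
E=\{t:\ x+tk''\in Q_\eps+2\pi\Z^n\}.
\]
Let $f=\sum c_je^{ij\cdot x}$ be a trigonometric polynomial whose frequencies
satisfy $|k''\cdot j|\le W$. Applying the lemma to $t\mapsto f(x+tk'')$, and
using $LW=R/p\ge1$, we obtain
\[
\sup_{V^\perp}|f|\le2(2ep^{n+1})^{2eR/p+1}\sup_{Q_\eps}|f|
\le e^R\sup_{Q_\eps}|f|.
\]
The mean value of $f$ over $V^\perp$ is $\sum_{j\in V}c_j$. Consequently there
is $G_2$ with
\[
G_2(j)=\one_V(j)\ \text{ whenever }|k''\cdot j|\le W,\qquad\norm{G_2}_*\le e^R.
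\]

\emph{Step 4: conclusion.} Let $m=\lceil(p+2)R\rceil$, so that $em\le3pR$. The
function
\[
S(t)=\Big(\frac{\sin(t/m)}{t/m}\Big)^m
\]
is the Fourier transform of a probability measure on $[-1,1]$, and
$|S(t)|\le e^{-m}$ for $|t|\ge3pR$. Define
\[
F_k(j)=G_1(j)\,G_2(j)\,S(Tq_k(j))\prod_{h=1}^nS(\eps j_h).
\]
This function has the required form, with total variation at most
$e^{(p+1)R}\le\exp(2p^{\kappa_n}/T)$, and $F_k(0)=1$.

Let $j\ne0$. If $\max_h|j_h|\ge3p^2R$ or $T|q_k(j)|\ge3pR$, then
$|F_k(j)|\le e^{(p+1)R-m}\le e^{-p}$. Otherwise $|j|<3\sqrt np^2R$ and
$|q_k(j)|<3R^2/p\le R^2/2$. Then \eqref{eq:kprime} gives
\[
2|k''\cdot j|\le|q_k(j)|+|j|^2+2|k'||j|\le2W.
\]
Thus $G_2(j)=0$ if $j\notin V$. If $j\in V$, then
$R^2/2>q_k(j)\ge|j|(|j|-2R/p)$. This forces $|j|\le R$, so $G_1(j)=0$.
\end{proof}

\begin{proposition}\label{prop:torus}
There is $C=C(n)$ such that, for $0<\eps,T\le1$ and $\theta,x_0\in\R^n$, every
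finite sum $u(t,x)=\sum_{k\in\theta+\Z^n}a_ke^{i(k\cdot x-t|k|^2)}$ satisfies
\[
\sum_k|a_k|^2\le\exp\Big(\frac C{\eps^{\kappa_n}T}\Big)
\int_0^T\!\!\int_{|x-x_0|<\eps}|u|^2\,dx\,dt.
\]
\end{proposition}

\begin{proof}
First let $p=1/\eps$ be large. Let $\varphi$ be $\beta_0(\cdot/\eps)$,
normalized to have integral one, and let
$\Phi(j)=\int\varphi(y)e^{ij\cdot y}dy=\hat\beta(j)/\hat\beta(0)$. By
\eqref{eq:beta}, $\Phi\ge0$ and $\sum\Phi(j)\le p^{n+1}$. For
$k\in\theta+\Z^n$, set $u_k=e^{-i(k\cdot x-t|k|^2)}u$ and
\[
b_k=\int\frac1{2T}\int_{-T}^T\int\varphi(y)\,u_k(t+s,x+y)\,dy\,ds\,d\mu_k(t,x).
\]
Since $u_k=\sum_ja_{k+j}e^{i(j\cdot x-tq_k(j))}$, Lemma~\ref{lem:multiplier}
gives $|b_k-a_k|\le e^{-p}\sum_j\Phi(j)|a_{k+j}|$. By Young's inequality,
\[
\norm{b-a}_{\ell^2}\le e^{-p}p^{n+1}\norm a_{\ell^2}\le\tfrac12\norm a_{\ell^2}.
\]
On the other hand, $b_k$ only involves the values of $u$ on
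$[-2T,2T]\times Q_{4\eps}$. Expand
$\one_{Q_{4\eps}}u(t)=\sum_{k\in\theta+\Z^n}c_k(t)e^{ik\cdot x}$ in
$L^2((-\pi,\pi)^n)$, and substitute this for $u$ in $b_k$. We find
\[
|b_k|\le\frac{\exp(2p^{\kappa_n}/T)}{2T}\int_{-2T}^{2T}
\sum_j\Phi(j)|c_{k+j}(t)|\,dt.
\]
The inequalities of Minkowski and Young and Parseval's identity now yield
\[
\norm a_{\ell^2}\le2\norm b_{\ell^2}\le
\frac{p^{n+1}\exp(2p^{\kappa_n}/T)}{T}
\int_{-2T}^{2T}\norm{u(t)}_{L^2(Q_{4\eps})}dt.
\]
To finish, apply the Cauchy--Schwarz inequality, translate in $(t,x)$, and
replace $(T,\eps)$ by $(T/4,c\eps)$ with $c=c(n)$ small.
\end{proof}

\subsection{Finite speed of propagation and the lower bound}

We compare the closed-loop resolvent with the free one by means of the wave
equation. The distance to $\omega$ plays a similar role in Miller's lower bound
for the cost of fast controls~\cite{Miller04}.

Square roots are principal, so that $\re\sqrt w=((|w|+\re w)/2)^{1/2}$. For
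$\sigma>0$, this formula gives
\begin{equation}\label{eq:sqrt1}
0\le\re\sqrt{2i\sigma-s}-\re\sqrt{-s}\le\sqrt\sigma,\qquad\im s\le\sigma,
\end{equation}
with equality on the left when $\im s=\sigma$. It also gives
\begin{equation}\label{eq:sqrt2}
\sqrt{(\sigma-\lambda/2)_+}\le\re\sqrt{2i\sigma-\lambda}\le\sqrt\sigma,
\qquad\lambda\ge0.
\end{equation}

\begin{proposition}\label{prop:lower}
Let $x_0\in\Omega$ and $d=\dist(x_0,\omega)>0$. There is $c>0$ such that, for
all large $\delta$,
\[
\ChatS(\delta)\ge c\,\delta^{-1-n/4}e^{d\sqrt\delta}.
\]
\end{proposition}

\begin{proof}
Let $M=C_{\rm S}(\delta,K)<\infty$. Write $A_K^*=i\widetilde H$, where
$\widetilde H=H-iK^*B$. The Laplace formula for the resolvent gives
$\|(\widetilde H-s)^{-1}\|\le M/(\delta-\im s)$ for $\im s<\delta$. Define
\[
D(s)=(\widetilde H-s)^{-1}-(H-s)^{-1},\qquad\im s<\delta,\quad s\notin[0,\infty).
\]
Since $\widetilde H=H$ on $\Ncal$, we have $D(s)Hv=sD(s)v$ for $v\in\Ncal$.

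Choose a smooth function $\psi\ge0$, compactly supported in the open ball of
radius $\delta^{-1/2}$ about $x_0$, such that $\norm\psi=1$,
$\norm{\nabla\psi}\le C\sqrt\delta$ and $\int\psi\ge c\delta^{-n/4}$. Let
$\ell=d-\delta^{-1/2}$ and $w(r)=\cos(r\sqrt H)\psi$. By finite speed of
propagation, $w(r)\in\Ncal$ for $|r|\le\ell$. Hence $v(r)=D(s)w(r)$ solves
$v''=-sv$ on this interval, with $v'(0)=0$. With $\zeta=\sqrt{-s}$, it follows
that $e^{\zeta\ell}v(0)=v(\ell)+v'(\ell)/\zeta$. Therefore
\begin{equation}\label{eq:resolvent-small}
\norm{D(s)\psi}\le e^{-\ell\re\sqrt{-s}}\norm{D(s)}
\big(1+C\sqrt{\delta/|s|}\big).
\end{equation}

Let $\sigma=\delta-1$, and put
\[
g(s)=\frac{e^{\ell\sqrt{2i\sigma-s}}}{(2i\sigma-s)^2},\qquad
\Sigma=\{\re s>-1,\ |\im s|<1\}.
\]
On $\overline\Sigma$, the function $g$ is holomorphic and $O(|s|^{-2})$, and
$(\widetilde H-s)^{-1}$ is holomorphic and bounded. Cauchy's formula and the
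spectral theorem give
\[
2\pi i\,g(H)\psi=\int_{\partial\Sigma}g(s)D(s)\psi\,ds.
\]
On $\{\im s\le\sigma\}\setminus\Sigma$ we have $\norm{D(s)}\le M+1\le2M$. By
\eqref{eq:sqrt1} and \eqref{eq:resolvent-small}, the integrand is $O(|s|^{-2})$
there. We may therefore move the contour to the line $\im s=\sigma$. On this
line the two exponentials cancel exactly and $|s|\ge\sigma$, so
\[
\norm{g(H)\psi}\le CM\int_\R\frac{d\tau}{\tau^2+\sigma^2}\le\frac{CM}\delta.
\]

Finally, there is $\lambda_*$, independent of $\delta$, such that
$\|\one_{[0,\lambda_*]}(H)\psi\|\ge c\int\psi$. On $\T^n$ or a bounded domain,
take the first eigenvalue, whose eigenfunction is positive at $x_0$. On $\R^n$,
take $\lambda_*=1$ and use the Fourier transform. By \eqref{eq:sqrt2},
$|g|\ge c\delta^{-2}e^{d\sqrt\delta}$ on $[0,\lambda_*]$. Thus
$M\ge c\delta^{-1-n/4}e^{d\sqrt\delta}$, with $c$ independent of $K$.
\end{proof}

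\subsection{Wave observability and the upper bound}

Transferring estimates from the wave equation to the Schr\"odinger equation is
the principle of Miller's transmutation method \cite{Miller04,Miller05}. Here
we use the reciprocal of the exponential that gave the lower bound. High
frequencies are handled by the resolvent argument of \cite{BZ,Miller05}. The
next two results use only the spectral theorem for $H\ge0$.

\begin{lemma}\label{lem:high}
Assume {\rm(W$_\ell$)}. Let $T>0$, $\Lambda=(2\pi\Gamma\ell/T)^2$ and
$\Pi_T=\one_{[\Lambda,\infty)}(H)$. Then
\[
\norm z^2\le\frac{8\Gamma^2}T\int_0^T\norm{BU(t)z}^2dt,\qquad z\in\Pi_TX.
\]
\end{lemma}

\begin{proof}
For $\mu\ge\Lambda$, $\lambda\ge0$ and $|r|\le\ell$, we have
$|\cos(r\sqrt\mu)-\cos(r\sqrt\lambda)|\le\ell\Lambda^{-1/2}|\mu-\lambda|$.
Hence (W$_\ell$) gives
\[
\norm v\le\frac T{2\pi}\norm{(H-\lambda)v}+\Gamma\norm{Bv},
\qquad v\in\Pi_TD(H).
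\]
This also holds for $\lambda<0$, since then $\norm{(H-\lambda)v}\ge\norm{Hv}$.
Let $z\in\Pi_TD(H)$ and $\phi(t)=\one_{[0,T]}(t)\sin(\pi t/T)$. Apply the
inequality to $v=\int e^{it\lambda}\phi(t)U(t)z\,dt$, and take the $L^2$ norm
in $\lambda$. Plancherel's theorem gives
\[
\norm\phi_{L^2}\norm z\le\frac T{2\pi}\norm{\phi'}_{L^2}\norm z
+\Gamma\norm{BU(\cdot)z}_{L^2(0,T;X)}.
\]
Since $\norm{\phi'}_{L^2}=(\pi/T)\norm\phi_{L^2}$ and $\norm\phi_{L^2}^2=T/2$,
the claim follows by density.
\end{proof}

\begin{proposition}\label{prop:upper}
Assume {\rm(W$_\ell$)}. There is an absolute constant $C$ such that
\[
\norm z\le C\Gamma^4(1+\ell)^2\delta^{3/2}e^{\ell\sqrt\delta}\,\Ecal_\delta(z),
\qquad z\in X,\quad\delta\ge1.
\]
\end{proposition}

\begin{proof}
Let $h(s)=e^{-\ell\sqrt{2i\delta-s}}/(2i\delta-s)$ and $|r|\le\ell$. We have
$|\cos(r\sqrt s)|\le e^{\ell\re\sqrt{-s}}$. By \eqref{eq:sqrt1}, the
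holomorphic function $\cos(r\sqrt s)h(s)$ is therefore bounded by
$|2i\delta-s|^{-1}$ on $\{\im s\le\delta\}$. The Paley--Wiener theorem for this
half-plane gives
\[
\cos(r\sqrt s)h(s)=\int_0^\infty k_r(t)e^{-\delta t}e^{-its}dt,
\qquad\norm{k_r}_{L^2}^2\le\frac1{2\delta}.
\]
Substitute $H$ for $s$, apply $B$, and use (W$_\ell$). This yields
\[
\norm{h(H)z}\le\Gamma(2\delta)^{-1/2}\Ecal_\delta(z).
\]
Let $z_1=\Pi_{1/\delta}z$ and $z_0=z-z_1$. By \eqref{eq:sqrt2},
$|h(\lambda)|\ge e^{-\ell\sqrt\delta}/(2\delta+\lambda)$ for $\lambda\ge0$. The
spectral support of $z_0$ lies in $[0,(2\pi\Gamma\ell\delta)^2]$, so
\[
\norm{z_0}\le C\Gamma^3(1+\ell)^2\delta^{3/2}e^{\ell\sqrt\delta}\Ecal_\delta(z).
\]
Lemma~\ref{lem:high} with $T=1/\delta$ gives
\[
\norm{z_1}\le C\Gamma\sqrt\delta\,\Ecal_\delta(z_1)
\le C\Gamma\big(\sqrt\delta\,\Ecal_\delta(z)+\norm{z_0}\big).
\]
Adding the two estimates completes the proof.
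\end{proof}

In one dimension, (W$_\ell$) can be checked with explicit constants.

\begin{corollary}\label{cor:one-d}
Let $\Omega_1$ be $\R$ or a circle, and let $\omega_1\subset\Omega_1$ be a
finite union of open intervals. Suppose that every point of $\Omega_1$ lies
within distance $r>0$ of $\omega_1$. Then, for large $\delta$,
\begin{equation}\label{eq:one-d}
\norm z\le C\delta^{9/2}e^{r\sqrt\delta}\,\Ecal_\delta(z).
\end{equation}
The same estimate holds on $\Omega_1\times\R^{n-1}$ and on
$\Omega_1\times\T^{n-1}$, whenever $\omega$ contains the cylinder over
$\omega_1$.
\end{corollary}

\begin{proof}
Let $h>0$ be small. Put
$w(t,x)=(\cos(t\sqrt H)v)(x)=\frac12(v(x+t)+v(x-t))$ and
$S=\sup_{|t|\le r+h}\norm{w(t)}_{L^2(\omega_1)}$. For $m\ge1$, we have the
telescoping identity
\[
v(x-mh)=\sum_{i=0}^mw((m-2i)h,x)-\sum_{i=0}^{m-1}w((m-1-2i)h,x+h).
\]
Let $b$ be the left endpoint of a component of $\omega_1$, and let
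$x\in(b,b+h)$. Then $x$ and $x+h$ lie in $\omega_1$. For $m\le r/h+1$, the norm
of $v$ in $L^2(b-mh,b-(m-1)h)$ is thus at most $(2m+1)S$. Right endpoints are
treated symmetrically. The resulting $O(1/h)$ intervals cover almost all of
$\Omega_1\setminus\omega_1$, so $\norm v\le Ch^{-3/2}S$.

This is (W$_{r+h}$) with $\Gamma=Ch^{-3/2}$. Proposition~\ref{prop:upper} with
$h=\delta^{-1/2}$ gives \eqref{eq:one-d}. For the last assertion, integrate the
square of \eqref{eq:one-d} in the remaining variables. The Schr\"odinger group
in those variables is unitary and commutes with $\one_{\omega_1}$.
\end{proof}

\subsection{Prefactor one}

When $\Ncal=\{0\}$, we look for Lyapunov operators close to the identity. Let
$\mathcal J$ be the set of $S\in\Lcal(X)$ which, for every $\eta>0$, can be
written as
\[
S=ZB+[A,Y]+E,\qquad Z,E\in\Lcal(X),\quad Y\in\mathcal C,\quad
\norm Y,\norm E\le\eta.
\]
This is a norm-closed subspace. If $S\in\mathcal J$ is self-adjoint, taking
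real parts gives
\begin{equation}\label{eq:J}
S\le[A,\re Y]+2\eta I+\eta^{-1}\norm Z^2B,\qquad\re Y=\tfrac12(Y+Y^*).
\end{equation}

\begin{lemma}\label{lem:J}
Suppose that $\Ncal=\{0\}$. Then $\mathcal J$ contains all compact operators.
If $\Omega=\T^n$, it also contains $I$.
\end{lemma}

\begin{proof}
For the first claim, it suffices to treat $Sv=\ip vgf$ with $f\in D(A)$. The
space $(I-A)^{-1}BX$ is dense, since its orthogonal complement is
$(I+A)\Ncal$. Hence $g=Bh+(I-A)\phi$, with $\phi\in D(A)$ as small in $X$ as we
like. With $Yv=\ip v\phi f$, we obtain
\[
Sv=\ip{Bv}hf-[A,Y]v+\ip v\phi(f+Af).
\]
Thus $S\in\mathcal J$.

Now let $\Omega=\T^n$. By duality, $\Ncal=\{0\}$ means that
$C_c^\infty(\omega)$ is dense in $H^{-2}(\T^n)$. Call $\tau=(V,\xi)$ a
\emph{type} if $V$ is a subspace spanned by integer vectors and
$\xi\in\pi_V\Z^n$, where $\pi_V$ is the orthogonal projection. There are
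countably many types. Given $\eta>0$, choose $\eta_\tau>0$ with
$2\sum_\tau\eta_\tau\le\eta$.

For each type, $|1+iq_\xi(j)|\ge c_\tau(1+|j|^2)$. So there is
$h_\tau\in C_c^\infty(\omega)$ such that $g_\tau=1-h_\tau$ satisfies
\begin{equation}\label{eq:type1}
\sum_{j\in\Z^n}\frac{|\hat g_\tau(-j)|^2}{|1+iq_\xi(j)|^2}\le\eta_\tau^2.
\end{equation}
Next choose $R_\tau$ so large that
\begin{equation}\label{eq:type2}
R_\tau^{-1}\sum_j|\hat g_\tau(j)|+\sum_{|j|>R_\tau}|\hat g_\tau(j)|\le\eta_\tau.
\end{equation}
Let $\Sigma_\tau$ be the set of $k\in\Z^n$ such that $\pi_Vk=\xi$ and
$|q_k(j)|\ge R_\tau$ for all $j\in\Z^n\setminus V$ with $|j|\le R_\tau$.

Finitely many sets $\Sigma_\tau$ cover $\Z^n$. If not, enumerate the types and
pick $k_m$ outside the first $m$ sets. After passing to a subsequence, for each
$j\in\Z^n$ the integers $k_m\cdot j$ are either eventually constant or tend to
infinity in modulus. Let $V$ be spanned by the vectors $j$ of the first kind.
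Then $\pi_Vk_m$ is eventually equal to some $\xi$, and $|q_{k_m}(j)|\to\infty$
for $j\notin V$. So $k_m\in\Sigma_{(V,\xi)}$ for all large $m$, a
contradiction.

Choose a finite partition of $\Z^n$ into sets
$\Sigma_\tau'\subset\Sigma_\tau$, with Fourier projections $P_\tau$. Put
$Z=\sum_\tau P_\tau h_\tau$, so that $Z=ZB$ and $I-Z=\sum_\tau P_\tau g_\tau$.
Define $Y$ by its matrix in the Fourier basis:
\[
Y_{k,k+j}=\frac{\hat g_\tau(-j)}{1+iq_k(j)},\qquad k\in\Sigma_\tau'.
\]
We estimate $P_\tau Y$ in two parts. For $j\in V$, we have $q_k(j)=q_\xi(j)$,
and the cosets $k+V$ with $k\in\Sigma_\tau'$ are distinct. The entries with
$j\in V$ thus form a matrix whose rows have disjoint supports. Its norm is at
most $\eta_\tau$ by \eqref{eq:type1}. The entries with $j\notin V$ form a sum
of weighted shifts, of total norm at most $\eta_\tau$ by \eqref{eq:type2}.
Hence $\norm Y\le\eta$.

Finally, $[A,Y]_{k,k+j}=iq_k(j)Y_{k,k+j}$, and trigonometric polynomials form a
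core for $A$. Therefore $Y\in\mathcal C$ and $I=ZB+[A,Y]+Y$.
\end{proof}

\begin{proposition}\label{prop:one}
Under the assumptions of Theorem~\ref{thm:dense}, $\Ncal=\{0\}$ implies
$\ChatS\equiv1$.
\end{proposition}

\begin{proof}
It suffices to find $c>0$ for which there are self-adjoint $Q\in\mathcal C$ of
arbitrarily small norm, and numbers $\mu=\mu(Q)>0$, such that
\begin{equation}\label{eq:Q}
[A,Q]+cI\le\mu B.
\end{equation}
Indeed, $P=I+(4\delta/c)Q$ then satisfies
$[A,P]+2\delta P\le(4\delta\mu/c)B$ as soon as $P\le2I$.
Lemma~\ref{lem:lyapunov} gives $\ChatS(\delta)\le1$ on letting $\norm Q\to0$.

On $\T^n$, \eqref{eq:Q} follows from Lemma~\ref{lem:J} and \eqref{eq:J}, with
$S=I$, $Q=-\re Y$ and $c=1/2$.

In the other two cases, let $G_T=T^{-1}\int_0^TU(-t)BU(t)\,dt$. We claim that
\begin{equation}\label{eq:essential}
G_T\ge2cI-S_T,
\end{equation}
with $S_T$ compact and self-adjoint, and $c>0$ independent of $T$.

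On a bounded domain, Lemma~\ref{lem:high} gives
$\Pi_TG_T\Pi_T\ge(8\Gamma^2)^{-1}\Pi_T$, and $I-\Pi_T$ has finite rank. This
proves the claim. On $\R^n$, we use the local smoothing estimate~\cite{CS}
\[
\int_0^T\norm{U(t)z}_{L^2(D)}^2dt\le C_{T,D}\norm z_{H^{-1/2}}^2,
\]
valid for bounded $D$, with $D=\R^n\setminus\omega$. It shows that the map
$z\mapsto(I-B)U(\cdot)z$ into $L^2(0,T;X)$ is the norm limit of its truncations
to bounded frequencies. These are Hilbert--Schmidt, so $I-G_T$ is compact and
\eqref{eq:essential} holds.

Let $f(t)=(1-t/T)_+$. Then $\norm{Y_f}\le T$, and $[A,Y_f]=B-G_T$ by
\eqref{eq:commutator}. By Lemma~\ref{lem:J}, we may apply \eqref{eq:J} to
$S_T$, with $\eta\le c/2$. Together with \eqref{eq:essential}, this gives
\eqref{eq:Q} for $Q=Y_f-\re Y$. Since $\norm Q\le T+\eta$, the proof is
complete.
\end{proof}

\subsection{Lower bounds from vanishing conditions}

Let $\Omega=\T^n$ with $n\ge2$. We now use Lemma~\ref{lem:test} with
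trigonometric polynomials that vanish to high order at prescribed points. For
large $\delta$, put $N=\lfloor\sqrt{\delta/(2n)}\rfloor$, and let $\mathcal P_N$
be the space of trigonometric polynomials of degree at most $N$ in each
variable. Its dimension exceeds $N^n$. For $\phi\in\mathcal P_N$ with
$\norm\phi_\infty=1$, write $v_m=(nN^2)^{-m}A^m\phi$. Bernstein's inequality
gives $\norm{\partial^\alpha v_m}_\infty\le N^{|\alpha|}$.

\begin{lemma}\label{lem:poly}
Let $M\ge1$ be an integer. Let $\Psi\in H^2(\T^n)$ equal $1$ a.e. on $\omega$,
and suppose that $\norm{\Psi v_m}_{H^2}\le\vartheta$ for $0\le m<M$. Then
\[
\ChatS(\delta)\ge c(n)\,N^{-n/2}\,(2^{-M}+\vartheta)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $u(t)=\sum_{m<M}t^mA^m\phi/m!$ and $z=(1-\Psi)u$. The coefficients of $z$
belong to $\Ncal$, and
\[
z'-Az=-\frac{t^{M-1}}{(M-1)!}A^M\phi-\Psi u'+A(\Psi u).
\]
Since $nN^2/\delta\le1/2$, we get
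$\int_0^\infty e^{-\delta t}\norm{z'-Az}dt\le C(2^{-M}+\vartheta)$. Also
$\norm{z(0)}\ge\norm\phi-\vartheta\ge cN^{-n/2}-\vartheta$. Apply
Lemma~\ref{lem:test} and use $\ChatS\ge1$.
\end{proof}

For $x\in\T^n$ and an integer $\nu\ge1$, consider the condition
\begin{equation}\label{eq:vanish}
\partial^\alpha\Delta^m\phi(x)=0,\qquad|\alpha|<\nu+2,\quad0\le m<M.
\end{equation}
Since $\partial_n^2=\Delta-\sum_{i<n}\partial_i^2$, it suffices to impose these
equations for $\alpha_n\le1$, $|\alpha|<\nu+2$ and $m<M+\nu+2$. Hence
\eqref{eq:vanish} follows from at most
\begin{equation}\label{eq:count}
2(M+\nu+2)(\nu+2)^{n-1}
\end{equation}
linear conditions on $\phi$. By Taylor's formula, it implies
\begin{equation}\label{eq:taylor}
|\partial^\alpha v_m(y)|\le N^2(enNs/\nu)^\nu,\qquad
|y-x|\le s,\quad|\alpha|\le2,\quad m<M.
\end{equation}

\begin{proposition}\label{prop:ball}
Let $n\ge2$, and let $L\ge1$ be an integer. If $\omega\subset\T^n$ is a ball of
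radius $\eps$ and $16enL\eps\le2^{-8L^2}$, then
\[
\liminf_{\delta\to\infty}\delta^{-1/2}\log\ChatS(\delta)\ge\frac{L\log2}{\sqrt{2n}}.
\]
\end{proposition}

\begin{proof}
Take $M=LN$ and $\nu=\lceil N/(8L)\rceil$. For large $N$, the number
\eqref{eq:count} is at most $4LN(N/(4L))^{n-1}\le N^n$. So some
$\phi\in\mathcal P_N$ with $\norm\phi_\infty=1$ satisfies \eqref{eq:vanish} at
the center of the ball. Fix a smooth $\Psi$, equal to $1$ on $\omega$ and
supported in the concentric ball of radius $2\eps$. By \eqref{eq:taylor},
Lemma~\ref{lem:poly} applies with
$\vartheta=C_\eps N^2(16enL\eps)^\nu\le C_\eps N^22^{-LN}$. This gives the
claim.
\end{proof}

\begin{proposition}\label{prop:dense}
For $n\ge4$, there is a dense open set $\omega\subset\T^n$ such that
\[
\liminf_{\delta\to\infty}\delta^{-1/2}\log\ChatS(\delta)\ge\frac{\log2}{\sqrt{2n}}.
\]
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on
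$[2,\infty)$. The function $\chi(\log|x|/\log s)$ is smooth, equals $1$ near
$0$, and is supported in $\{|x|\le s\}$. Since $n\ge4$, its squared $H^2$ norm
is $O(1/|\log s|)$ as $s\to0$.

Let $(x_j)_{j\ge1}$ be dense in $\T^n$, and put $a_j=2^{-j-4}$ and
$s_j=a_je^{-1/a_j}/(en)$. By the preceding observation, we can choose
successively smooth functions $\psi_j$, supported in $\{|x-x_j|\le s_j\}$ and
equal to $1$ on an open neighborhood $\omega_j$ of $x_j$, such that
\[
\Psi_j=\psi_j\prod_{i<j}(1-\psi_i)
\qquad\text{satisfies}\qquad
\norm{\Psi_j}_{H^2}\le2^{-j}e^{-1/a_j}.
\]
Put $\omega=\bigcup_j\omega_j$ and $\Psi=\sum_j\Psi_j\in H^2$. The partial sums
of this series are $1-\prod_{i\le J}(1-\psi_i)$, so $\Psi=1$ a.e. on $\omega$.

Take $M=N$. For each $j$ with $a_jN\ge1$, impose \eqref{eq:vanish} at $x_j$
with $\nu_j=\lceil a_jN\rceil$. Since $\nu_j+2\le4a_jN\le N$, the total number
of conditions is at most
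\[
\sum_j4N(4a_jN)^{n-1}\le16N^n\sum_ja_j=N^n.
\]
So there is a solution $\phi\in\mathcal P_N$ with $\norm\phi_\infty=1$. If
$a_jN\ge1$, then \eqref{eq:taylor} bounds the derivatives of $v_m$ of order at
most two by $N^2e^{-N}$ on the support of $\Psi_j$. If $a_jN<1$, then
$\norm{\Psi_j}_{H^2}\le2^{-j}e^{-N}$. In both cases,
\[
\norm{\Psi_jv_m}_{H^2}\le C2^{-j}N^2e^{-N},\qquad m<N.
\]
Lemma~\ref{lem:poly} with $\vartheta=CN^2e^{-N}$ gives
$\ChatS(\delta)\ge cN^{-n/2}2^N$, as required.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:torus}, \ref{thm:constant},
and~\ref{thm:dense}}\label{sec:assembly}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Proposition~\ref{prop:torus} with $\theta=0$ gives \eqref{eq:torus-obs} by
density. Taking $T=\delta^{-1/2}$ in \eqref{eq:cost-prefactor} gives
\eqref{eq:torus-upper}. If $\omega$ is not dense, the lower bound in
\eqref{eq:law} follows from Proposition~\ref{prop:lower}.
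\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Part (i) follows from Proposition~\ref{prop:lower}, and part (ii) from
Proposition~\ref{prop:upper} and \eqref{eq:gramian}.

For (iii), Corollary~\ref{cor:one-d} with $r=\rho$ and \eqref{eq:gramian} give
$\ChatS(\delta)\le C\delta^4e^{\rho\sqrt\delta}$. On $\T^n$, the supremum
defining $\rho$ is attained. On $\R^n$ it need not be, but the constant and the
threshold in Proposition~\ref{prop:lower} are independent of $x_0$ and uniform
for $d\in[\rho/2,\rho]$, so we may let $d\to\rho$. In both cases
$\ChatS(\delta)\ge c\delta^{-1-n/4}e^{\rho\sqrt\delta}$, which proves
\eqref{eq:sharp}.

For (iv), use Proposition~\ref{prop:ball} with the largest admissible $L$. For
small $\eps$, it satisfies $L\ge c\sqrt{\log(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The first assertion of (i) is Proposition~\ref{prop:one}. If $0\ne v\in\Ncal$,
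then $Av\ne0$, and Lemma~\ref{lem:test} with $z(t)=v$ gives
$\ChatS(\delta)\ge\delta\norm v/\norm{Av}$.

For $n\le3$, the elements of $D(A)$ are continuous. Hence $\Ncal=\{0\}$ when
$\omega$ is dense. When it is not, the lower bound in \eqref{eq:law} comes from
Proposition~\ref{prop:lower}. In the three settings, the upper bound comes from
Theorem~\ref{thm:torus}, from Corollary~\ref{cor:one-d} and \eqref{eq:gramian},
and from Theorem~\ref{thm:constant}(ii), respectively. This proves (ii).

Part (iii) follows from Proposition~\ref{prop:dense} and
\eqref{eq:torus-upper}.
\end{proof}

\section{Applications to Specific Geometries}

We return to the three classes of examples in~\cite{HQW}.

\subsection{Flat tori}

Theorem~\ref{thm:torus} covers all open control regions. For those that depend
on one variable, the limit can always be computed.

\begin{corollary}\label{cor:strip}
Let $\omega=\omega_1\times\T^{n-1}$, where $n\ge1$ and $\omega_1\subset\T$ is
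any nonempty open set. Then
\[
\lim_{\delta\to\infty}\frac{\log\ChatS(\delta)}{\sqrt\delta}=\rho.
\]
\end{corollary}

\begin{proof}
Let $r>\rho$. By compactness, $\omega_1$ contains finitely many open intervals
whose $r$-neighborhoods cover $\T$. By Corollary~\ref{cor:one-d} and
\eqref{eq:gramian}, the upper limit is at most $r$. The lower limit is at least
$\rho$ by Theorem~\ref{thm:constant}(i).
\end{proof}

\subsection{The whole space}

\begin{corollary}
Let $\Omega=\R^n$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\R^n\setminus\omega$ is a centrally symmetric convex body with
inradius $r$, in particular a closed ball of radius $r$, then
$\log\ChatS(\delta)=r\sqrt\delta+O(\log\delta)$.
\item If $\omega$ contains all the $2\pi\Z^n$-translates of a ball of radius
$\eps\le1$, then \eqref{eq:torus-obs} and \eqref{eq:torus-upper} hold. If
moreover $\omega$ is not dense, then \eqref{eq:law} holds.
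\end{enumerate}
\end{corollary}

Qualitative controllability in case (ii) is due to T\"aufer~\cite{Taufer}.

\begin{proof}
In (i), we have $\rho=r$, and the largest ball centered at the center of
symmetry has radius $r$. It touches the boundary at two antipodal points. The
supporting hyperplanes at these points bound a slab of width $2r$, so
Theorem~\ref{thm:constant}(iii) applies.

For (ii), let $z=\int a(\xi)e^{ix\cdot\xi}d\xi$ with $a\in C_c^\infty(\R^n)$.
Apply Proposition~\ref{prop:torus} to
$u_\theta=\sum_{k\in\theta+\Z^n}a(k)e^{i(k\cdot x-t|k|^2)}$. By Poisson
summation and Parseval's identity,
\[
\int_{[0,1)^n}|u_\theta(t,x)|^2d\theta=\sum_{m\in\Z^n}|(U(t)z)(x+2\pi m)|^2.
\]
Integration in $\theta$ and density give \eqref{eq:torus-obs}. The other claims
follow from \eqref{eq:cost-prefactor} and Proposition~\ref{prop:lower}.
\end{proof}

\subsection{Bounded smooth domains}

Suppose that generalized geodesics continue uniquely at $\partial\Omega$. Let
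$L_\omega$ be the supremum of the lengths of those that avoid $\omega$. The
theorem of Bardos, Lebeau and Rauch~\cite{BLR} states that, for $T>L_\omega$,
the solutions of $w''+Hw=0$ satisfy
\[
\norm{w(0)}^2+\norm{w'(0)}_{H^{-1}}^2\le C\int_0^T\norm{Bw(t)}^2dt.
\]
It also holds on $\T^n$.

\begin{corollary}
Let $\Omega$ be a bounded domain as above, or $\T^n$, and let
$L_\omega<\infty$. Then
\[
\rho\le\liminf_{\delta\to\infty}\frac{\log\ChatS(\delta)}{\sqrt\delta}
\le\limsup_{\delta\to\infty}\frac{\log\ChatS(\delta)}{\sqrt\delta}
\le\frac{L_\omega}2.
\]
If $\Omega$ is an interval, the limit exists and equals $\rho$ for every
$\omega$. If $n\le3$ and $\omega$ is dense, then $\ChatS\equiv1$.
\end{corollary}

\begin{proof}
For $\ell>L_\omega/2$, apply the wave estimate with $T=2\ell$ to
$w(t)=\cos((t-\ell)\sqrt H)v$. Since $\norm v=\norm{w(\ell)}$ is bounded by a
constant times the norm of the initial data, we obtain (W$_\ell$). The
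inequalities now follow from Theorem~\ref{thm:constant}(i)--(ii), and the last
assertion from Theorem~\ref{thm:dense}(ii). On an interval, odd reflection
reduces the estimate \eqref{eq:one-d} to a circle without changing $\rho$. The
proof of Corollary~\ref{cor:strip} then applies.
\end{proof}

\end{document}
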